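# The regularity spectrum of the arrival time: gaps, analyticity and sharp thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huang and Zhu proved that the arrival time of a convex plane curve is $C^{24,\alpha}$ and need not be $C^{24,1}$. We show that this is the first of infinitely many sharp thresholds. A planar convex arrival time is either real analytic or has Zygmund regularity exactly $k^2$ for an integer $k\ge5$. The exponents $25$, $36$, $49$ and all sufficiently large squares are attained. In every dimension we prove the corresponding dichotomy, and we show that all but finitely many of the admissible exponents are attained.

## 1. Introduction

Let $\Omega\subset\mathbb R^{n+1}$, $n\ge1$, be a bounded convex domain with smooth boundary. The mean curvature flow $M_t$ of $\partial\Omega$ shrinks at a time $T$ to a round point [GH, H1], which we take to be the origin. The *arrival time*, defined by $U=t$ on $M_t$, solves
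$$\Delta U-\frac{D^2U(DU,DU)}{|DU|^2}=-1 .\tag{1}$$

### Previous results

Huisken [H2] proved $U\in C^2$, and Kohn and Serfaty [KS] proved $U\in C^3$ for $n=1$. Šešum [Se] showed that $C^3$ can fail for $n\ge2$. Strehlke [St1] realized every leading correction $|x|^{k(k-1)/n}H(x)$ to the arrival time of a ball, where $H$ is a homogeneous harmonic polynomial of degree $k\ge 2$.

The best known results are those of Huang and Zhu [HZ1, HZ2].

- For $n\ge2$, $U\in C^{2,2/n}$.
- For $n=1$, $D^{24}U$ is log-Lipschitz and need not be Lipschitz. If the logarithmic term of degree 25 is absent, then $U\in C^{26,\alpha}$ for all $\alpha<1$.
- Every nonzero leading correction occurs for some non-smooth arrival time. In the plane, the examples with leading mode $j$ are not $C^{(j^2+j-1)^2}$. For $j>2$ this only bounds their regularity from above.

### New results

Put
$$d_k=k+\frac{k(k-1)}n,\qquad \delta=\frac1{2n}.$$
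Call an integer $k\ge2$ *special* if $2n\mid k(k-1)$, that is, if $d_k-k$ is an even integer. For $n=1$ every $k$ is special and $d_k=k^2$.

**Theorem A.** *Exactly one of the following holds.*

1. *$U$ is real analytic in $\Omega$.*
2. *There are an integer $k\ge2$, called the index of $U$, a homogeneous harmonic polynomial $H\neq0$ of degree $k$, and a polynomial $P$, such that $U=P+S+R$ near $0$. Here*
$$S=\begin{cases}|x|^{d_k-k}H(x)\log|x|,&k\text{ special},\\ |x|^{d_k-k}H(x),&\text{otherwise},\end{cases}\qquad |D^\beta R|\le C_\beta|x|^{d_k+\delta-|\beta|}\ \text{ for all }\beta .$$

*In the second case $U$ is analytic away from $0$. With $d=d_k$, its exact regularity near $0$ is as follows.*

- *If $d\notin\mathbb Z$, then $U\in C^{\lfloor d\rfloor,\,d-\lfloor d\rfloor}$, and the Hölder exponent is optimal.*
- *If $d\in\mathbb Z$ and $k$ is not special, then $U\in C^{d-1,1}\setminus C^d$.*
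- *If $k$ is special, then $U\notin C^{d-1,1}$, but $D^dU\in\mathrm{BMO}$ and*
$$|D^{d-1}U(x+h)+D^{d-1}U(x-h)-2D^{d-1}U(x)|\le C|h| .\tag{2}$$

**Theorem B.** *For every $n\ge1$, all but finitely many integers $k\geq 2$ occur as indices. For $n=1$ the indices $5$, $6$ and $7$ occur.*

For non-special $k$ the examples are due to Strehlke. The new content of Theorem B is the special case, which in the plane is the only case.

Planar indices are at least $5$, because $U\in C^{24}$ by [HZ1]. We therefore obtain the following strengthening of the main theorem of [HZ1].

**Corollary.** *Let $n=1$.*

1. *Always $D^{25}U\in \mathrm{BMO}_{\rm loc}$, and the Zygmund estimate (2) holds locally with $d=25$. This is strictly stronger than the log-Lipschitz bound.*
2. *If $U\in C^{k^2-1,1}$, then $U\in C^{(k+1)^2-1,\alpha}$ for all $\alpha<1$. The conclusion fails with $\alpha=1$ for $k=4,5,6$ and for all large $k$. In particular, $C^{24,1}$ implies $C^{35,\alpha}$, and this is sharp.*
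3. *If $U\in C^\infty$, then $U$ is real analytic.*

The analytic case includes the disc and the Angenent oval, for which $U=T+\log\cos x_1-\log\cosh x_2$. We do not classify the analytic solutions, and we do not determine the finite exceptional set in Theorem B.

### Results used

Apart from standard analysis, the proofs of Theorems A and B use the expansion (4) below, from [HZ1], and two arithmetic theorems.

**(D)** [D, DS] As $N\to\infty$ with $N\equiv3\pmod 8$, the points $X/\sqrt N$, where $X\in\mathbb Z^3$ and $|X|^2=N$, become equidistributed on $S^2$.

**(S)** [Sa, Theorem 1.2] Fix a modulus $q$ and a nonempty open set $\mathcal O\subset S^4$. The following holds for all large $N$ and all $\lambda\in\mathbb Z^5$. Suppose that for each prime $p$ the equation $\sum X_i^2=N$ has a solution in $\lambda+q\mathbb Z_p^5$. Then it has a solution in $\lambda+q\mathbb Z^5$ with $X/\sqrt N\in\mathcal O$.

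## 2. The first singular term

Set $s=e^{-\tau}=\sqrt{2n(T-t)}$ and write $M_t=\{se^{v(\omega,\tau)}\omega:\omega\in S^n\}$. The mean curvature flow of radial graphs becomes
$$v_\tau+Av=\mathcal N(v),\qquad A=-\tfrac1n\Delta_{S^n}-2,\tag{3}$$
where
$$\mathcal N(v)=1-e^{-2v}-2v+\frac{e^{-2v}-1}{n}\Delta v-\frac{e^{-2v}}n\,\frac{\nabla^2v(\nabla v,\nabla v)}{1+\nabla v\cdot\nabla v}.$$
Let $\mathcal H_j$ be the space of spherical harmonics of degree $j$. On $\mathcal H_j$ the operator $A$ equals $\mu_j:=d_j-2\in\frac1n\mathbb Z$.

In this normalization, [HZ1, Theorem 1.7] gives, for every $J\ge1$,
$$v=\sum_{j=2}^{J}e^{-j\tau/n}F_j(\omega,\tau)+O\big(e^{-(J/n+\delta)\tau}\big).\tag{4}$$
The $F_j$ are polynomials in $\tau$ with smooth coefficients, and every derivative of the remainder obeys the same bound. In particular $v$ and all its derivatives are $O(e^{-\tau/n})$.

**Proposition 2.1.** *Either $U\in C^\infty$, or $U=P+S+R$ as in Theorem A, with the stated regularity at $0$.*

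*Proof.* Let $V=T-U$, $r=|x|$ and $\rho=-\log r$. The function $u(\omega,\rho)=\tau-\rho$ solves $u=v(\omega,\rho+u)$, and $V=r^2e^{-2u}/(2n)$.

The iterates $u_0=0$, $u_{j+1}=v(\omega,\rho+u_j)$ satisfy $u-u_j=O(e^{-(j+1)\rho/n})$. By Taylor's formula each $u_j$ has an expansion of the form (4). Hence $u$ has one in $C^0$, to all orders. All derivatives of $u$ are bounded, by implicit differentiation, so interpolation shows that the expansion may be differentiated. Thus
$$V\sim\frac{r^2}{2n}+\sum_{d\in\frac1n\mathbb Z,\ d>2}r^dQ_d(\omega,\log r),$$
with $Q_d$ polynomial in $\log r$. The remainder after degree $d$ has $D^\beta$-derivatives $O(r^{d+\delta-|\beta|})$.

If every term is a polynomial in $x$, then $U$ is smooth. Otherwise let $W=r^dQ(\omega,\log r)$ be the first non-polynomial term, and let $P_0$ be the sum of the earlier terms. Equation (1) reads
$$\mathcal P(V):=|DV|^2(\Delta V-1)-D^2V(DV,DV)=0 .$$
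The linearization of $\mathcal P$ at $r^2/(2n)$ is $n^{-2}(nr\partial_r+\Delta_{S^n})$. Therefore
$$\mathcal P(P_0)+n^{-2}(nr\partial_r+\Delta_{S^n})W=O(r^{d+\delta}).$$
Since $\mathcal P(P_0)$ is a polynomial, $(r\partial_r+\frac1n\Delta_{S^n})W=r^dG(\omega)$ is a homogeneous polynomial, possibly zero. With $\ell=\log r$, the $\mathcal H_j$-components satisfy
$$(\partial_\ell+d-d_j)Q^{(j)}=G^{(j)} .$$

Recall that for $0\ne Y\in\mathcal H_j$ the function $r^dY$ is a polynomial exactly when $d-j\in\{0,2,4,\dots\}$. Every homogeneous polynomial is a finite sum of such terms.

If $d_j\ne d$, then $Q^{(j)}=G^{(j)}/(d-d_j)$, so this component of $W$ is a polynomial. Hence $d=d_k$ for some $k\ge2$, and $Q^{(k)}=Y+\ell G^{(k)}$ with $Y\in\mathcal H_k$. If $k$ is special, then $r^dY$ is a polynomial, so $G^{(k)}\neq0$. If $k$ is not special, then $G^{(k)}=0$, so $Y\ne0$. This gives $U=P+S+R$.

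For non-special $k$, the bounds $|D^\beta(S+R)|\le Cr^{d-|\beta|}$ give the stated regularity.

For special $k$ we have $R\in C^d$, and $D^\beta S=c_\beta\log r+O(1)$ when $|\beta|=d$. So $D^dU\in \mathrm{BMO}$. The function $F=D^{d-1}S$ is continuous and satisfies $|D^2F|\le C/r$. Its second differences with $|h|=1$ are therefore bounded on $\mathbb R^{n+1}$. Since $F(\lambda x)-\lambda F(x)$ is linear in $x$, scaling gives (2).

Finally, $C^{d-1,1}$ regularity would make $S$ equal to a polynomial up to $O(r^d)$, which is false for special $k$. For non-special $k$, the excluded regularity would make $S$ equal to a polynomial up to $o(r^d)$, which is also false. ∎

The index can be read off from $v$. Call $f(\omega,s)$ *even* if it is smooth for $|s|$ small, vanishes at $s=0$, and satisfies $f(-\omega,-s)=f(\omega,s)$. Define
$$\operatorname{ord}v=\sup\{M:\ v-f=O(s^M)\text{ uniformly as }s\downarrow0,\text{ for some even }f\}.$$
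Let $f$ be even and $0\neq Y\in\mathcal H_k$. Then $\operatorname{ord}v=\mu_k$ in each of the cases
$$v=f+s^{\mu_k}Y\log s+O(s^{\mu_k}),\qquad\text{or}\qquad v=f+s^{\mu_k}Y+o(s^{\mu_k})\ \text{ with $k$ not special}.\tag{5}$$
In the second case the reason is that $\mu_k$ is either not an integer or has the opposite parity to $k$.

**Lemma 2.2.** *If $U$ is smooth, then $v$ is the restriction of an even function. If $U$ has index $k$, then $\operatorname{ord}v=\mu_k$.*

*Proof.* Take $P=U$ in the smooth case. The function $2ns^{-2}\big(T-P(se^{f}\omega)\big)$ is smooth in $(\omega,s,f)$. It is invariant under $(\omega,s)\mapsto(-\omega,-s)$ and equals $e^{2f}$ at $s=0$. Setting it equal to $1$ defines an even function $f$, by the implicit function theorem.

In the smooth case $v=f$. In the other case, the equation $T-U(se^v\omega)=s^2/(2n)$ gives $v=f+ns^{-2}S(s\omega)+o(s^{\mu_k})$, which has the form (5). ∎

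## 3. From approximate solutions to flows

Let $B=A+3\ge1$ and $\|f\|_j=\|B^{j/2}f\|_{L^2}$. Fix an integer $m>n/2+3$, so that $H^{m+1}\subset C^4$.

In this section we use only that $\mathcal N$ is an analytic function of the 2-jet that vanishes to second order at $0$. For complex-valued $f,g$ that are small in $H^{m+1}$, the Moser product estimates give
$$\|\mathcal N(f)-\mathcal N(g)\|_m\le C(\|f\|_{m+1}+\|g\|_{m+1})\|f-g\|_{m+2}+C(\|f\|_{m+2}+\|g\|_{m+2})\|f-g\|_{m+1}.\tag{6}$$
On a time interval put $\mathbb X=L^2H^{m+2}\cap C_bH^{m+1}$ and $\mathbb Y=L^2H^m$. Then $\mathcal N$ maps the $\epsilon$-ball of $\mathbb X$ holomorphically into $\mathbb Y$, with Lipschitz constant $O(\epsilon)$.

The next lemma is a variant of the stable manifold constructions in [St1, HZ2].

**Lemma 3.1.** *Let $w$ be a finite sum of terms $\tau^je^{-\mu\tau}F(\omega)$, with $\mu>0$ and $F$ real and smooth. Suppose that*
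$$\mathcal E:=w_\tau+Aw-\mathcal N(w)=O(e^{-(\mu_k+\delta)\tau})\quad\text{in }H^m.$$
*Then (3) has a smooth real solution for large $\tau$ with $v=w+o(e^{-\mu_k\tau})$ in $C^2$.*

*Proof.* Let $M=\mu_k+\delta/2$, which is not an eigenvalue of $A$. Writing $v=w+e^{-M\tau}f$, we must solve
$$f_\tau+(A-M)f=e^{M\tau}\big(\mathcal N(w+e^{-M\tau}f)-\mathcal N(w)-\mathcal E\big)\quad\text{on }[\tau_0,\infty).$$
We have $|i\nu+\mu_j-M|\ge c(|\nu|+\mu_j+3)$ for all real $\nu$ and all $j$. Extension by zero and the Fourier transform in $\tau$ therefore give a right inverse of $\partial_\tau+A-M$. It maps $\mathbb Y$ into $L^2H^{m+2}\cap H^1H^m\subset\mathbb X$, with norm bounded independently of $\tau_0$.

By (6), the size and the Lipschitz constant of the right side on the unit ball of $\mathbb X$ tend to $0$ as $\tau_0\to\infty$. The contraction principle gives a solution. It is classical, hence smooth by parabolic regularity. ∎

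Since $v\to0$ in $C^2$, the corresponding hypersurfaces are strictly convex for large $\tau$ and shrink to the origin. Any one of them may be taken as $\partial\Omega$.

## 4. Smooth implies analytic

We now complete the proof of Theorem A. Near the origin, the idea is to show that $v$ is periodic in imaginary time. Steps 0 and 1 use Angenent's parameter trick [A].

**Step 0: analyticity away from the origin.** The logarithm $\varphi(\omega,t)$ of the radial function of $M_t$ solves an analytic, rotation-invariant parabolic equation $\varphi_t=F(\varphi)$. For $\lambda$ near $1$ and $Z\in\mathfrak{so}(n+1)$ near $0$, put $\psi(\omega,\sigma)=\varphi(e^{\sigma Z}\omega,t_0+\lambda\sigma)$. Then
$$\psi_\sigma=\lambda F(\psi)+(Z\omega)\cdot\nabla\psi,$$
with initial value independent of $(\lambda,Z)$. By Schauder theory and the analytic implicit function theorem, $\psi\in C^{2+\alpha,1+\alpha/2}$ depends analytically on $(\lambda,Z)$. Evaluating at a point with $\sigma>0$ shows that $\varphi$ is jointly analytic. Since $\varphi_t<0$, $U$ is analytic in $\Omega\setminus\{0\}$.

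**Step 1: complex time.** *For every $h>0$ there is $\tau_1$ such that $v$ extends to an $H^{m+1}$-valued holomorphic function on*
$$\Sigma=\{\operatorname{Re}\tau>\tau_1,\ |\operatorname{Im}\tau|<h\}.$$
*The extension solves (3) and satisfies $\|v\|_{m+1}\le Ce^{-\operatorname{Re}\tau/n}$.*

Fix $L>2h$ and let $\lambda\in\mathbb C$, $|\lambda-1|<1/2$. Pairing with $B^{m+1}u$ shows that the solution of $u_\sigma+\lambda Au=g$ on $[0,L]$ satisfies
$$\|u\|_{\mathbb X}\le C_L(\|u(0)\|_{m+1}+\|g\|_{\mathbb Y}).$$
It depends holomorphically on $\lambda$. For large $\tau_0$, Picard iteration and (6) now give a unique small solution $u^\lambda$ of
$$u_\sigma+\lambda Au=\lambda\mathcal N(u),\qquad u(0)=v(\tau_0).$$
It is holomorphic in $\lambda$ and has norm $O(e^{-\tau_0/n})$.

For real $\lambda$, uniqueness gives $u^\lambda(L)=v(\tau_0+\lambda L)$. So $v$ extends to the disc of radius $L/2$ about $\tau_0+L$. By the identity theorem these extensions agree on overlaps and solve (3). This proves the claim.

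From now on assume $U\in C^\infty$. Fix $h>2\pi+n\pi/2$ and put
$$f(\tau)=v(\tau+2\pi i)-v(\tau).$$

**Step 2: $f$ decays faster than every exponential on the real axis.** By Lemma 2.2,
$$v=\sum_{1\le j<J}v_j(\omega)e^{-j\tau}+r_J,$$
where the exponents $j$ are integers and $\|r_J\|_0\le C_Je^{-J\tau}$ for real $\tau$. The function $r_J$ is bounded and holomorphic on $\Sigma$.

Apply the two-constants theorem to the subharmonic function $\log\|r_J\|_0$, on an upper half-disc centred at the real point $\tau$ with a fixed radius in $(2\pi,h)$. This gives
$$\|r_J(\tau+2\pi i)\|_0\le C_J'e^{-cJ\tau},$$
where $c>0$ is a harmonic measure, independent of $J$ and $\tau$. Since $f=r_J(\cdot+2\pi i)-r_J$ for every $J$, the claim follows.

**Step 3: $f$ decays doubly exponentially.** We use the Dirichlet quotient, as in the classical theory of backward uniqueness [BT]. See [St2] for the related unique continuation theorem at the round solution.

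Let $g=e^{-3\tau}f$ for real $\tau$. Subtracting two copies of (3) gives $g'=-Bg+Kg$. Here $K(\tau)$ is a second-order operator with complex coefficients that are $O(e^{-\tau/n})$ in $C^1$. So for large $\tau$, with $\epsilon=Ce^{-\tau/n}\le\frac12$,
$$\|Kg\|_0\le\epsilon\|Bg\|_0,\qquad|\langle Kg,g\rangle|\le\epsilon\langle Bg,g\rangle .$$
In particular $\|g\|_0$ is nonincreasing, and we may assume that it never vanishes. Put
$$\Lambda=\frac{\langle Bg,g\rangle}{\|g\|_0^2},\qquad y=\frac{\|(B-\Lambda)g\|_0}{\|g\|_0}.$$
Then $-2\Lambda\le(\log\|g\|_0)'\le-\Lambda/2$, and
$$\Lambda'=\frac{2\operatorname{Re}\langle g',(B-\Lambda)g\rangle}{\|g\|_0^2}\le-2y^2+2\epsilon y(y+\Lambda)\le\epsilon^2\Lambda^2 .$$
Thus $(1/\Lambda)'\ge-\epsilon^2$.

Suppose $1/\Lambda(\tau)>\int_\tau^\infty\epsilon^2$ at some time. Then $\Lambda$ stays bounded, so $g$ decays at most exponentially, contradicting Step 2. Hence $\Lambda\ge ce^{2\tau/n}$ for all large $\tau$. Integrating gives
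$$\|f(\tau)\|_0\le C\exp(-c'e^{2\tau/n}).$$

**Step 4: $f=0$.** In the variable $\zeta=e^{\tau/n}$, the function $f$ is bounded and holomorphic on a half-plane $\operatorname{Re}\zeta\ge\zeta_0$. It is $O(e^{-c'\zeta^2})$ on the real axis.

For any $M>0$, the function $e^{M(\zeta-\zeta_0)}f$ is bounded in each of the two quadrants, by the Phragmén–Lindelöf principle. By the maximum principle in the half-plane, it is then bounded by $\sup\|f\|_0$. Letting $M\to\infty$ gives $f=0$.

**Step 5: conclusion.** The function $v$ is $2\pi i$-periodic and tends to $0$. It is therefore a $C(S^n)$-valued holomorphic function of $s=e^{-\tau}$ in a disc, vanishing at $s=0$. The maps $s\mapsto se^{v(\omega,s)}$ have uniformly bounded holomorphic inverses $s(\omega,r)$ on a fixed disc $|r|\le r_0$. Cauchy's estimates give
$$T-U(r\omega)=\frac{s(\omega,r)^2}{2n}=\sum_jP_j(\omega)r^j,\qquad\sup_{S^n}|P_j|\le Cr_0^{-j}.$$
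Since $U$ is smooth, the $P_j$ are the homogeneous Taylor polynomials of $T-U$. For real vectors $x,y$,
$$P_j(x+iy)=\frac{2^j}{2\pi}\int_0^{2\pi}P_j(x\cos\phi+y\sin\phi)\,e^{ij\phi}\,d\phi .$$
Hence $|P_j(z)|\le C(2|z|/r_0)^j$ on $\mathbb C^{n+1}$. So $\sum P_j$ converges in a complex ball, and $U$ is analytic at $0$. Together with Proposition 2.1, this proves Theorem A. ∎

## 5. Every large index occurs

If $k$ is not special, apply Lemma 3.1 to $w=e^{-\mu_k\tau}Y$ with $0\ne Y\in\mathcal H_k$. By (5) and Lemma 2.2, the resulting flow has index $k$.

For special $k$ we create a logarithm by a resonance of Poincaré–Dulac type (compare [FHS]). We choose five modes that resonate with the mode $k$ and have no earlier resonance. We then show that their interaction does not vanish.

### 5.1 The high-frequency interaction

Let $\xi=(\xi_1,\dots,\xi_5)\in(\mathbb R^n)^5$. For nonempty $I\subset[5]=\{1,\dots,5\}$ put
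$$\xi_I=\sum_{i\in I}\xi_i,\qquad e_I=|\xi_I|^2-\sum_{i\in I}|\xi_i|^2,\qquad t^I=\prod_{i\in I}t_i .$$
We define numbers $\sigma_I$ and $\gamma_I$ recursively, starting from $\sigma_{\{i\}}=1$. For $|I|\ge2$, let $\gamma_Ie^{i\xi_I\cdot y}$ be the coefficient of $t^I$ in
$$-\frac{D^2f(Df,Df)}{1+Df\cdot Df},\qquad f(y)=\sum_{\emptyset\ne J\subsetneq I}\sigma_Jt^Je^{i\xi_J\cdot y}.\tag{7}$$
For $2\le|I|\le4$ let $\sigma_I=\gamma_I/e_I$.

Put $\mathcal S=\{\xi:|\xi_{[5]}|^2=\sum|\xi_i|^2=1\}$. It contains the collinear configuration $\xi^*=\frac15(2,2,2,2,-3)$, placed along the first coordinate axis.

**Lemma 5.1.** *On a neighbourhood $\mathcal U$ of $\xi^*$ we have $|\xi_i|^2>1/7$, $e_I\ne0$ for $2\le|I|\le4$, and $\gamma_{[5]}\ne0$.*

*Proof.* It suffices to check this at $\xi^*$. There $|\xi_i|^2\ge 4/25$, and the numbers $25e_I$ belong to $\{8,-12,24,-16,48\}$.

In one variable, (7) equals $\partial_y(-f_y^3/3+f_y^5/5-\cdots)$. So $\sigma_J=0$ when $|J|$ is even. Put $\pi_J=\prod_{j\in J}(i\xi_j)$. For $|J|=3$ we get $\gamma_J=-2i\xi_J\pi_J$, and hence $i\xi_J\sigma_J=2\xi_J^2\pi_J/e_J$. Consequently
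$$\gamma_{[5]}=i\pi_{[5]}\Big(24-4\sum_{|J|=3}\frac{\xi_J^2}{e_J}\Big)=i\pi_{[5]}\Big(24-4\Big(4\cdot\frac{36}{24}-6\cdot\frac1{16}\Big)\Big)=\frac32\,i\pi_{[5]}\ne0 .\qquad∎$$

### 5.2 Choice of the modes

Let
$$\mathcal F=\{\alpha\in\mathbb Z_{\ge0}^5:\ 2\le|\alpha|\le6,\ \min_i\alpha_i=0\}.$$
Given degrees $b_1,\dots,b_5$, write $m_\alpha=\sum\alpha_i\mu_{b_i}$. For $n\ge2$ let $\mathcal V_\alpha=C^\infty(S^n)$. For $n=1$ let $\mathcal V_\alpha$ be the span of the functions $e^{i(\ell\cdot b)\theta}$ with $\ell\in\mathbb Z^5$ and $|\ell_i|\le\alpha_i$.

**Lemma 5.2.** *For every large special $k$ there are special $b_1,\dots,b_5$ and $\xi=\xi(k)\in(\mathbb R^n)^5$ such that:*

- (a) *$\sum\mu_{b_i}=\mu_k$, $|\xi_i|=b_i/k$ and $|\xi_{[5]}|=1$.*
- (b) *As $k\to\infty$, $\xi(k)$ accumulates only in $\mathcal U\cap\mathcal S$. For $n\ge2$ it converges to a configuration of pairwise non-parallel vectors.*
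- (c) *$A-m_\alpha$ is invertible on $\mathcal V_\alpha$ for every $\alpha\in\mathcal F$.*

*Proof for $n=1$.* Here $\mathcal S$ is a 3-sphere. Consider the finitely many quadratic forms
$$q_{\alpha,\ell}(\xi)=(\ell\cdot\xi)^2-\sum\alpha_i\xi_i^2,\qquad\alpha\in\mathcal F,\quad|\ell_i|\le\alpha_i .$$
Each of them omits some variable. The equation $\sum_{i<j}\xi_i\xi_j=0$ of the cone $\mathbb R\mathcal S$ can generically be solved for that variable. So each nonzero form is not identically zero on $\mathcal S$, and hence vanishes only on a null subset of $\mathcal S$.

Let $\iota$ be the isometry of $\mathcal S$ that fixes $\xi_5$ and reflects $\xi_1,\dots,\xi_4$ about their mean. It fixes $\xi^*$. Choose $\xi^0\ne\iota\xi^0$ so that both points lie in $\mathcal U\cap\mathcal S$ and avoid these null sets.

Choose an integer $a_5=k\xi_5^0+O(1)$ with $L=k-a_5$ odd. Then
$$N=4(k^2+8-a_5^2)-L^2\equiv3\pmod 8 ,$$
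and $N/k^2$ has a positive limit. For an integer solution of $x^2+y^2+z^2=N$, put
$$(a_1,\dots,a_4)=\tfrac14(L+x+y+z,\ L+x-y-z,\ L-x+y-z,\ L-x-y+z).$$
The numbers $L,x,y,z$ are odd. So the $a_i$ are integers, after replacing $(x,y,z)$ by its negative if necessary. They satisfy $\sum_{i=1}^5a_i=k$ and $\sum_{i=1}^5(a_i^2-2)=k^2-2$.

By (D) we can prescribe the limiting direction of $(x,y,z)$ up to this sign. We can thus arrange that $\xi(k)=a/k$ accumulates only at $\xi^0$ and $\iota\xi^0$. Put $b_i=|a_i|$.

The eigenvalues of $A-m_\alpha$ on $\mathcal V_\alpha$ are $q_{\alpha,\ell}(a)+2(|\alpha|-1)$. Such an eigenvalue is positive if the form is identically zero. Otherwise its absolute value is at least $ck^2$.

*Proof for $n\ge2$.* Choose $\xi^0\in\mathcal U\cap\mathcal S$ with pairwise non-parallel vectors. To do so, perturb $\xi^*$ transversally to its axis, adjust the first component of $\xi_5$, and rescale. The map
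$$\xi\mapsto(|\xi_1|,\dots,|\xi_5|,|\xi_{[5]}|)$$
is a submersion at $\xi^0$. So it suffices to find special $b_i$ satisfying (c), with $\sum\mu_{b_i}=\mu_k$ and $b_i/k\to|\xi_i^0|$.

Put $X_i=2b_i+n-1$ and $\kappa=(n-1)^2+8n$, so that $4n\mu_{b_i}=X_i^2-\kappa$. The equation $\sum\mu_{b_i}=\mu_k$ becomes
$$\sum X_i^2=N:=(2k+n-1)^2+4\kappa .$$
Condition (c) holds if none of the integers
$$F_\alpha(X)=4nm_\alpha+\kappa=\sum\alpha_iX_i^2-(|\alpha|-1)\kappa$$
is a square. Fix distinct primes $p_\alpha\equiv3\pmod4$, one for each $\alpha\in\mathcal F$, all larger than $6n\kappa$. We construct suitable local solutions.

*Primes $p\mid n$.* By Hensel's lemma, $t(2nt+n-1)=4$ has a root in $\mathbb Z_p$. Take $b=(2nt,0,0,0,k)$. Then $\sum\mu_{b_i}=6-2-2-2+\mu_k=\mu_k$, and $b_i(b_i-1)\in2n\mathbb Z_p$.

*The prime $2$, when $n$ is odd.* Write $\kappa=x_1^2+\dots+x_4^2$ and take $X=(2x_1,\dots,2x_4,2k+n-1)$. The $b_i$ are integers, and $b_i(b_i-1)\in2n\mathbb Z_2$.

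*The prime $p=p_\alpha$.* We claim that there is a nonzero solution modulo $p$ for which $F_\alpha$ is a quadratic non-residue.

Two entries of $\alpha$ coincide, say $\alpha_1=\alpha_2$. Since $X_1^2+X_2^2$ takes every value in $\mathbb F_p$, the variables $X_3,X_4,X_5$ can be chosen freely. On the quadric,
$$F_\alpha=\sum_{i\ge3}(\alpha_i-\alpha_1)X_i^2+C,\qquad C=\alpha_1N-(|\alpha|-1)\kappa .$$
If at least two of the coefficients are nonzero, this takes every value in $\mathbb F_p$. Otherwise $\alpha$ is a permutation of $(0,0,0,0,j)$ or of $(1,1,1,1,0)$. Then $F_\alpha=aX_i^2+C$ with $a\not\equiv0$. In the first case $C\not\equiv0$, and in the second $a=-1$.

This polynomial takes $(p+1)/2$ values. If they were all squares, they would be exactly the squares of $\mathbb F_p$. Summing them would give $C\equiv0$, and then $a$ would be a square. Both cases exclude this, so a non-residue is attained.

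If the solution found is $X=0$, replace it by a nonzero common zero of $\sum X_i^2$ and $\sum\alpha_iX_i^2$, which exists by Chevalley's theorem. This proves the claim. The solution lifts to $\mathbb Z_p$ by Hensel's lemma.

*All other primes.* There is a solution modulo $p$ with $X_3=1$, and it lifts.

Now apply (S) with the fixed modulus $q=4n\prod p_\alpha$ and with shrinking neighbourhoods of $(|\xi_1^0|,\dots,|\xi_5^0|)\in S^4$. The resulting $b_i$ are special integers with all the required properties. ∎

### 5.3 The construction

Take the $b_i$ from Lemma 5.2, and take real harmonics $Y_i\in\mathcal H_{b_i}$. Consider a formal series $W=\sum_{\alpha\ne0}t^\alpha W_\alpha$ with linear part $\sum t_iY_i$. Let $G_\alpha$ be the coefficient of $t^\alpha$ in $\mathcal N(W)$. It depends only on the $W_\beta$ with $\beta\le\alpha$ and $\beta\ne\alpha$.

For large $k$ we have $\mu_{b_i}>\mu_k/7$. So every $\alpha$ with $|\alpha|\ge2$ and $m_\alpha\le\mu_k$ either lies in $\mathcal F$ or equals $\mathbf1=(1,\dots,1)$.

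For $\alpha\in\mathcal F$ define $W_\alpha=(A-m_\alpha)^{-1}G_\alpha$. This is possible by (c), because $G_\alpha\in\mathcal V_\alpha$ by induction. Let $\mathcal T=\mathcal T(Y_1,\dots,Y_5)$ be the projection of $G_{\mathbf1}$ to $\mathcal H_k$. Define $W_{\mathbf1}\perp\mathcal H_k$ by $(A-\mu_k)W_{\mathbf1}=G_{\mathbf1}-\mathcal T$. Put
$$w=\sum_{0<m_\alpha\le\mu_k}s^{m_\alpha}W_\alpha+\tau s^{\mu_k}\mathcal T .$$

Since $b_i$ is special, $\mu_{b_i}$ is a positive integer with the same parity as $b_i$. Hence $W_\alpha(-\omega)=(-1)^{m_\alpha}W_\alpha(\omega)$, so the first sum is even. By construction, $w$ solves (3) up to an error $O(s^{\mu_k+1/2})$. By Lemma 3.1, (5) and Lemma 2.2, there is a flow of index $k$ whenever $\mathcal T\ne0$.

The next lemma therefore proves the first assertion of Theorem B.

**Lemma 5.3.** *For large special $k$, the map $\mathcal T$ is not identically zero.*

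*Proof.* The map $\mathcal T$ is 5-linear, so we may test it on complex harmonics. Write $\omega=(x_0,x')\in\mathbb R\times\mathbb R^n$ and let $o=(1,0)$. Take
$$Y_j=Z_j:=\Big(x_0+i\,\frac{x'\cdot\xi_j}{|\xi_j|}\Big)^{b_j},\qquad Z_I=\prod_{j\in I}Z_j,\qquad Z=(x_0+i\,x'\cdot\xi_{[5]})^k .$$
The function $Z$ is a spherical harmonic of degree $k$. Identify subsets of $[5]$ with multi-indices. It suffices to show that $\int G_{[5]}\bar Z\ne0$.

We use the following feature of $\mathcal N$. A monomial of degree $j$ in its Taylor series contains at most $j+1$ derivatives. The monomials with exactly $j+1$ derivatives are those of $1/n$ times the expression (7).

*The case $n=1$.* Here $Z_I=e^{ik\xi_I\theta}$, and $A-m_I$ multiplies this function by $k^2e_I+O(1)$. Induction gives
$$W_I=k^{|I|-1}(\sigma_I+o(1))Z_I\quad(|I|\le4),\qquad G_{[5]}=k^6(\gamma_{[5]}+o(1))Z .$$
Lemma 5.1 completes this case.

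*The case $n\ge2$.* We have $|Z_j|^2=(1-|x'_\perp|^2)^{b_j}$, where $x'_\perp$ is the component of $x'$ orthogonal to $\xi_j$. By (b),
$$|Z_I|\le e^{-ck|x'|^2}\qquad\text{for }|I|\ge2 .\tag{8}$$
Likewise, a product of derivatives of at least two different $Z_j$ is $O(k^{-\infty})$ outside any fixed neighbourhood of $\pm o$. Near $\pm o$ we have $\nabla Z_j=k\vartheta_jZ_j$, where $\vartheta_j$ is bounded in $C^\infty$ and $\vartheta_j(o)=i\xi_j$.

Fix a small neighbourhood of $\{\pm o\}$. We write $F\simeq k^q\sigma Z_I$ if, for every $L$,
$$F=k^qaZ_I+O(k^{-L})\quad\text{in }C^L .$$
Here $a$ is required to be antipodally symmetric, supported in that neighbourhood, bounded in $C^\infty$ uniformly in $k$, and to satisfy $a(o)=\sigma+O(1/k)$. We claim that
$$nG_I\simeq k^{|I|+1}\gamma_IZ_I\quad(2\le|I|\le5),\qquad W_I\simeq k^{|I|-1}\sigma_IZ_I\quad(2\le|I|\le4).$$

We argue by induction on $|I|$. A product of $j$ factors $W_J$, over a partition of $I$, has order $k^{|I|-j}$. Each derivative contributes at most one factor $k$, and the leading contribution at $o$ replaces $\nabla$ by $ik\xi_J$. The feature of $\mathcal N$ noted above now gives the formula for $G_I$.

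Next,
$$n(A-m_I)(aZ_I)=k^2(Ea+k^{-1}\mathcal Da)Z_I .$$
Here $\mathcal D$ is a differential operator with coefficients bounded in $C^\infty$, and
$$E=-\Big(\sum_{j\in I}\vartheta_j\Big)\cdot\Big(\sum_{j\in I}\vartheta_j\Big)-\sum_{j\in I}|\xi_j|^2 .$$
For $2\le|I|\le4$, the value $E(o)=e_I$ is bounded away from zero. So $E$ is bounded away from zero on our neighbourhood, if that was chosen small enough.

Let $g$ be the amplitude of $nG_I$. The truncated series $a=\sum_{j<L'}(-k^{-1}E^{-1}\mathcal D)^jE^{-1}g$ makes $k^{|I|-1}aZ_I$ solve the equation for $W_I$, up to any prescribed power of $1/k$. By (c), the eigenvalues of $A-m_I$ lie in $\frac1n\mathbb Z\setminus\{0\}$. Its inverse thus has norm at most $n$ for every norm $\|\cdot\|_j$. So the approximate solution differs negligibly from $W_I$, and the claim follows.

Finally, substitute $x'=y/\sqrt k$ near $o$. For a unit vector $e$,
$$\log(x_0+i\,x'\cdot e)=i\,x'\cdot e-\tfrac12\big(|x'|^2-(x'\cdot e)^2\big)+O(|x'|^3).$$
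The linear terms cancel in $Z_{[5]}\bar Z$. Hence $Z_{[5]}\bar Z\to e^{-Q(y)}$, with $Q$ a real positive definite quadratic form. The point $-o$ contributes the same amount as $o$, because $\sum b_i\equiv\mu_k\equiv k\pmod2$. By (8) and dominated convergence,
$$n\int_{S^n}G_{[5]}\bar Z=2k^{6-n/2}\Big(\gamma_{[5]}(\xi^0)\int_{\mathbb R^n}e^{-Q}+o(1)\Big).$$
By Lemma 5.1 this is nonzero for large $k$. ∎

## 6. The planar indices 5, 6 and 7

The index 5 is due to Huang and Zhu. The computation below recovers it along with 6 and 7.

Let $n=1$ and write the support function of $M_t$ as $h=s(1+\eta(\theta,\tau))$. The flow $h_t=-1/(h+h_{\theta\theta})$ becomes
$$\eta_\tau+A\eta=(\eta-\eta_\tau)(\eta+\eta_{\theta\theta}).\tag{9}$$
Dividing by $1+\eta+\eta_{\theta\theta}$ and rearranging gives the form (3), with nonlinearity $-(\eta+\eta_{\theta\theta})^2/(1+\eta+\eta_{\theta\theta})$. So Lemma 3.1 applies to approximate solutions of (9).

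Regarding $\theta$ as a unit vector, we have
$$1+\eta(\theta)=\max_\omega e^{v(\omega)}\,\omega\cdot\theta,\qquad e^{-v(\omega)}=\max_\theta\frac{\omega\cdot\theta}{1+\eta(\theta)} .$$
Both transformations are Lipschitz in $C^0$ near $0$. Both preserve even functions, because the maxima are nondegenerate at $s=0$. Hence $\operatorname{ord}\eta=\operatorname{ord}v$.

**The formal solution.** For a list $I=(a_1,\dots,a_q)$ of integers with $|a_i|\ge2$, put
$$l_I=\sum a_i,\qquad m_I=\sum(a_i^2-2),\qquad E_I=\tfrac12(l_I^2-2-m_I)=\sum_{i<j}a_ia_j+q-1 .$$
Set $\zeta_{(a)}=1/(a^2-1)$. Define recursively
$$g_J=E_J\zeta_J,\qquad f_J=(l_J^2-1-E_J)\zeta_J,\qquad\Gamma_I=\sum_{\{J,J'\}}(f_Jf_{J'}-g_Jg_{J'}).$$
The sum runs over unordered partitions of the positions of $I$ into two nonempty parts. For $q\ge2$ put $\zeta_I=\Gamma_I/E_I$ if $E_I\ne0$, and $\zeta_I=0$ otherwise. In particular,
$$f_{(a)}=1,\qquad g_{(a)}=0,\qquad g_{(a,b)}=1,\qquad f_{(a,b)}=\frac{a^2+ab+b^2-2}{ab+1}.$$

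For real parameters $c_2,c_3,\dots$ let $c_I=\prod c_{|a_i|}$, and set
$$\hat\eta=-\sum_I\frac{\zeta_Ic_I}{q!}\,s^{m_I}e^{il_I\theta}.$$
Substitute this into (9), using $1+m_J=l_J^2-1-2E_J$. The left side minus the right side equals
$$\sum_jX_j\,s^{j^2-2}\cos j\theta,\qquad X_j=4\sum_{q\ge2,\ l_I=j,\ m_I=j^2-2}\frac{\Gamma_Ic_I}{q!}.$$
The polynomial $X_j$ involves only $c_2,\dots,c_{j-1}$.

The weights $a^2-2$ are $2,7,14,23,\dots$. No list of length at least two has $m_I=2$ or $m_I=7$. Those with $m_I=14$ consist of two entries $\pm3$ or of seven entries $\pm2$, and then $l_I\neq4$. Thus $X_2=X_3=X_4=0$.

Suppose $X_j=0$ for $j<k$ and $X_k\ne0$. Truncate $\hat\eta$ after order $s^{k^2-2}$ and subtract $X_k\tau s^{k^2-2}\cos k\theta$. Lemma 3.1, (5) and Lemma 2.2 then give a flow of index $k$.

**Three coefficients.** For $j=5,6,7$, only one list in $X_j$, up to order, contains $\pm(j-1)$. Indeed, the remaining weight $2j-1$ must come from one entry $\pm3$ and $j-4$ entries $\pm2$, and the condition $l_I=j$ fixes the signs. The three lists are
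$$(4,3,-2),\qquad(5,-3,2,2),\qquad(6,3,2,-2,-2).$$
We show that $\Gamma\ne0$ for each.

For the first list,
$$\Gamma=\frac{35}{13}-\frac{10}7-1=\frac{24}{91}.$$

For the second list,
$$f_{(5,-3)}=-\tfrac{17}{14},\quad f_{(5,2)}=\tfrac{37}{11},\quad f_{(-3,2)}=-1,\quad f_{(2,2)}=2,$$
$$f_{(5,-3,2)}=-\tfrac{236}{77},\quad f_{(5,2,2)}=\tfrac{2592}{143},\quad f_{(-3,2,2)}=0 .$$
Therefore
$$\Gamma=-\frac{472}{77}+\frac{2592}{143}+\Big(-\frac{17}7-1\Big)+2\Big(-\frac{37}{11}-1\Big)=-\frac{160}{1001}.$$

For the third list we work modulo 17. The values of $E_J$ on proper sublists are:

| Length | Values of $E_J$ |
|---|---|
| 2 | $19,\ 13,\ -11,\ 7,\ -5,\ -3,\ 5$ |
| 3 | $38,\ \pm2,\ -18,\ -6$ |
| 4 | $17,\ -11,\ -13,\ -7$ |

The value 17 occurs only for $J_0=(6,3,2,-2)$, which appears twice. So $\Gamma-2\cdot\frac{63}{17}\Gamma_{J_0}$ is 17-integral.

Modulo 17, the values of $f$ on
$$(6,3),\quad(6,2),\quad(6,-2),\quad(3,2),\quad(3,-2),\quad(2,-2)$$
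are $5,13,10,0,-1,5$. Its values on
$$(6,3,2),\quad(6,3,-2),\quad(6,2,-2),\quad(3,2,-2)$$
are $12,16,9,14$. Hence
$$\Gamma_{J_0}\equiv(12+16+9+14)+(25-13+0-3)\equiv9\pmod{17}.$$
So $\Gamma$ is not 17-integral, and in particular it is nonzero.

**Conclusion.** Take $c_2=c_3=1$. For $j=5,6,7$, the polynomial $X_j$ is then affine in $c_{j-1}$ with nonzero slope. Given $k\in\{5,6,7\}$, we can choose $c_4,\dots,c_{k-1}$ successively so that $X_j=0$ for $j<k$ and $X_k\ne0$. This completes the proof of Theorem B. ∎
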